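\documentclass[10pt,twoside]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,url,a4wide}

\title{Stable irrationality of diagonal complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thmi}{Theorem}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{num}[thm]{}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{thm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gh}{gh}
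\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We prove that a smooth complex Fano complete intersection of $c$ diagonal hypersurfaces of degree $d$ is never stably rational, provided $d$ is large with respect to $c$ and the Fano index satisfies an explicit bound. The bound always allows index one, and it reaches about half the dimension when $d$ is a power of $2$. There is no genericity assumption: the result holds for every member of these families. The obstruction is a differential form on a reduction modulo a prime factor of $d$, constructed with Witt vectors and a stable weighting of the coefficients.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In \cite{Kol}, J.~Koll\'ar showed that many Fano hypersurfaces are irrational by degenerating them to inseparable covers in characteristic $p$, where they acquire differential forms. The specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} allowed Totaro \cite{Tot} to turn these forms into an obstruction to stable rationality. Many more degenerations have been used since: see \cite{Sch,Hot,BBPZ} for hypersurfaces and \cite{CL,NO} for complete intersections.

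These arguments start from a well chosen singular variety and conclude for the varieties which degenerate to it. They reach the very general member of a family, and sometimes the members whose coefficients satisfy suitable congruences, but not an arbitrary smooth member. This is not a mere defect of the method: a very general intersection of three quadrics in $\PP^7$ is not stably rational, while some smooth ones are rational \cite{HPT}.

\bigskip

Thus arises the problem of finding families of Fano complete intersections in which \emph{every} smooth member is stably irrational. Two classical tools apply to all the members of a family, and neither solves it. Birational rigidity covers the complete intersections of index one and large dimension \cite{Zhu}, but gives only irrationality. Torsion in cohomology obstructs stable rationality, and does occur on some Fano varieties \cite{AM,OR}, but the cohomology of a smooth complete intersection is torsion free.

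We solve this problem with the complete intersections of diagonal hypersurfaces
$$
X_u=\{u_1x_1^d+\dots+u_Nx_N^d=0\} \subset \PP^{N-1}_\CC,
\qquad u_1,\dots,u_N \in \CC^c.
$$
The smooth ones form a closed subfamily of the family of all smooth complete intersections of multidegree $(d,\dots,d)$. They depend on $(c-1)(N-c-1)$ parameters, so that the interesting case for us is $c \geq 2$. In this article, we prove the following result:

\begin{thmi}
Let $p$ be a prime, and let $p^r$, with $r \geq 1$, be the exact power of $p$ dividing $d$. Assume that $d \geq 8c(r+2)$ and
$$
cd<N \leq c\left(d+\frac dp+\dots+\frac d{p^r}-1\right)+1.
$$
Then the torsion order of every smooth complete intersection $X_u$ is divisible by $p$. In particular, $X_u$ has no decomposition of the diagonal, and it is neither stably rational nor retract rational.
\end{thmi}

A variant with a weaker assumption on $d$ is included in Theorem \ref{thm:main}; it covers the prime degrees $d \geq 6c-1$. The inequality $cd<N$ says that $X_u$ is Fano, and the upper bound always allows $N=cd+1$. So the stable rationality problem for diagonal complete intersections of index one is settled in each codimension for all large degrees (Corollary \ref{cor:index_one}). When $d$ is a power of $2$, the index can be about half the dimension. We do not know of an earlier proof that all these varieties are irrational. Small degrees, and indices above the stated bound, are not treated here. Some upper bound on $N$ is necessary: Fiammengo and L\"uders \cite[th.~1.7]{FL} show that Fermat hypersurfaces of prime degree $d$ and dimension at least $2d-4$ have a decomposition of the diagonal.

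\bigskip

The principle of the proof is that a diagonal equation of degree divisible by $p$ degenerates modulo $p$ whatever its coefficients are. We write the equations as ghost components of Witt vectors. This gives a model whose special fiber is an inseparable cover of degree $p^{cr}$, on which the construction of Koll\'ar produces differential forms. Reduction modulo $2$ was recently used in the same spirit by Ottem \cite{Ott}, for an explicit quartic double solid.

The difficulty is that we cannot choose the coefficients. The vectors $u_i$ may satisfy many linear relations modulo $p$, and the singularities of the special fiber are then out of control. We deal with this in two steps.
\begin{itemize}
\item Using Langton's elementary modifications \cite{Lan} and a theorem of Fujishige on submodular functions, we normalize the $u_i$ so that their reductions are stable for suitable \emph{integral} weights. These weights are the exponents of a monomial which enters the definition of our form.
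\item We prove that this form vanishes along every valuation centered in the singular locus. The estimate (Proposition \ref{prop:estimate}) uses the stability of the weights and no other information on the singularities. Because differential forms have transfers, such a form defines a homomorphism on the Chow group of $0$-cycles of the singular fiber.
\end{itemize}
The idea of replacing a resolution of singularities by the vanishing of the obstruction over the singular locus is due to Schreieder \cite{Sch}, in the setting of unramified cohomology.

Section \ref{sec:problem} contains the precise statement. The tools are gathered in section \ref{sec:preparation}, and the proof is given in section \ref{sec:proof}. The last section gives corollaries and examples.

\section*{Notations and conventions}

The letter $k$ denotes a perfect field of characteristic $p$. Differential forms on a $k$-scheme are relative to $k$. If $M$ is a matrix with entries in a $k$-algebra, $M^{(j)}$ is obtained by raising each entry to the power $p^j$.

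We put $[N]=\{1,\dots,N\}$. For $b \in \ZZ^N$ and $F \subset [N]$, we put $b(F)=\sum_{i \in F} b_i$ and $|b|=b([N])$. Given vectors $a_1,\dots,a_N$, the rank $\rho(F)$ is the dimension of the span of the $a_i$, $i \in F$. We call $F$ a \emph{basis} if these vectors form a basis of the ambient space.

Discrete valuations are normalized and denoted by $v$. The valuation of a vector is the minimum of the valuations of its entries.

\section{The rationality problem} \label{sec:problem}

\subsection{Diagonal complete intersections}

\begin{num}
Let $c \geq 1$, $d \geq 2$, $N \geq c+2$, and consider vectors $u_1,\dots,u_N \in \CC^c$. We denote by $X_u \subset \PP^{N-1}_\CC$ the subscheme defined by the $c$ equations $\sum_i u_ix_i^d=0$.

By the Jacobian criterion, $X_u$ is smooth of codimension $c$ if and only if the $u_i$ are \emph{in general position}: any $c$ of them are linearly independent. It is then connected, with canonical bundle $\cO(cd-N)$. When $N>cd$ it is a Fano variety, and we call $N-cd$ its \emph{index}.

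The isomorphism class of $X_u$ does not change if we apply an element of $\GL_c(\CC)$ to all the $u_i$, or if we multiply each $u_i$ by a nonzero scalar.
\end{num}

\begin{num} \label{num:torsion}
Let $X$ be a smooth complex Fano variety, $o \in X(\CC)$ a point, and $\delta \in X(\CC(X))$ the generic point. The class $\delta-o$ has finite order in $CH_0(X_{\CC(X)})$. This order is the \emph{torsion order} of $X$ (see \cite{CL}). It is equal to $1$ if and only if $X$ has a decomposition of the diagonal. This is the case when $X$ is retract rational, and in particular when $X$ is stably rational \cite[1.4, 1.5]{CTP}.
\end{num}

\subsection{The main statement}

\begin{num} \label{num:numbers}
Write $d=mp^r$ with $r \geq 1$ and $m$ prime to $p$. We put
$$
P=1+p+\dots+p^{r-1}, \qquad
\sigma=d+mP=d+\frac dp+\dots+\frac d{p^r}.
$$
\end{num}

\begin{thm} \label{thm:main}
Assume that $cd<N \leq c(\sigma-1)+1$, and that one of the following conditions holds:
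\begin{enumerate}
\item[(a)] $d-mP \geq 2c(r+2)-2$;
\item[(b)] $d \geq 8c(r+2)$.
\end{enumerate}
Then for any $u_1,\dots,u_N \in \CC^c$ in general position, the torsion order of $X_u$ is divisible by $p$.
\end{thm}

The assumptions will be used through the following lemma.

\begin{lm} \label{lm:numbers}
Under the assumptions of the theorem, let $\tau$ be the least integer such that $N \leq c(\tau-1)+1$, and put $\theta=\lfloor (\sigma-\tau)/(m(p+1)) \rfloor$. Then:
\begin{enumerate}
\item $d<\tau \leq \sigma$, \ $\tau \geq 2c(r+2)$ \ and \ $c\tau-N \leq 2c-2$;
\item $0 \leq \theta \leq p^{r-1}$;
\item $\tau-mP+m\theta>2c(r+2)-2$.
\end{enumerate}
\end{lm}
\begin{proof}
The bounds on $N$ give $d<\tau \leq \sigma$. Each of (a) and (b) implies $d \geq 2c(r+2)-1$, and the minimality of $\tau$ gives $N \geq c(\tau-2)+2$. This proves (1). Point (2) follows from $0 \leq \sigma-\tau<mP$ and $P \leq (p+1)p^{r-1}$.

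Let $Q$ be the left hand side of (3). As $Q>d-mP$, case (a) is clear. In case (b) it is enough to show $Q>d/4$. If $p$ is odd, $mP<d/2$ and we are done. If $p=2$, then $mP=d-m$, so that $Q>m$. Moreover $m\theta>(2d-m-\tau)/3-m$, which gives $3Q>2\tau-d-m>d-m$. Adding these two inequalities, we get $4Q>d$.
\end{proof}

\section{Preparations} \label{sec:preparation}

\subsection{Differential forms and zero-cycles}

\begin{num} \label{num:log}
Let $R$ be a discrete valuation ring essentially of finite type over $k$, with fraction field $L$ and uniformizer $\pi$. As $k$ is perfect, $\Omega^1_R$ is free and $d\pi$ is part of a basis. So
$$
\Omega^1_R(\log)=\Omega^1_R+R\dlog\pi
$$
is a lattice in $\Omega^1_L$. For $\eta \in \Omega^j_L$, we let $v(\eta)$ be the supremum of the integers $n$ such that $\eta \in \pi^n\Lambda^j\Omega^1_R(\log)$. The following properties are immediate:
\begin{itemize}
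\item[(V1)] $v(df) \geq v(f)$ and $v(\dlog f) \geq 0$ for $f \in L^\times$.
\item[(V2)] $v(\eta \wedge \eta') \geq v(\eta)+v(\eta')$.
\item[(V3)] If $v(\eta)>0$, then $\eta \in \pi\Omega^j_R+d\pi \wedge \Omega^{j-1}_R$. Thus $\eta$ is regular, and its image in $\Omega^j_{R/\pi}$ is zero.
\end{itemize}
\end{num}

\begin{df} \label{df:boundary}
Let $Y$ be a proper $k$-scheme and $U \subset Y$ a smooth open subscheme. A form $\eta \in H^0(U,\Omega^j)$ \emph{vanishes at the boundary} if $v(h^*\eta)>0$ for any $R$ as above and any $k$-morphism $h:\Spec R \rightarrow Y$ sending the generic point into $U$ and the closed point outside $U$.
\end{df}

\begin{num} \label{num:transfers}
The presheaf $\Omega^j$ on smooth $k$-schemes extends to a presheaf with transfers, that is, to an additive contravariant functor for finite correspondences (see \cite{CR} and R\"ulling's appendix to \cite{KSY}). Passing to the limit, the same holds on essentially smooth $k$-schemes.

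Let $K$ be a finitely generated extension of $k$. For any finite extension $K'/K$, the transpose of $\Spec K' \rightarrow \Spec K$ gives a trace $\Tr_{K'/K}:\Omega^j_{K'} \rightarrow \Omega^j_K$. Traces are transitive, and the composite of restriction and trace is multiplication by $[K':K]$.

Let $C$ be a regular proper integral curve over $K$. For $\eta \in H^0(C,\Omega^j)$ and $f \in K(C)^\times$, we have
\begin{equation} \label{eq:reciprocity}
\sum_{z \in C} v_z(f)\Tr_{\kappa(z)/K}\big(\eta(z)\big)=0.
\end{equation}
Indeed, we can assume $f:C \rightarrow \PP^1_K$ is finite. The transpose of its graph sends $\eta$ to an element of $H^0(\PP^1_K,\Omega^j)=\Omega^j_K$. The left hand side of \eqref{eq:reciprocity} is the difference of the values of this element at $0$ and $\infty$.
\end{num}

The next result is a version for singular schemes of the obstruction used in \cite[lem.~2.2]{Tot}.

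\begin{prop} \label{prop:obstruction}
Assume $\eta \in H^0(U,\Omega^j)$ vanishes at the boundary. For any finitely generated extension $K/k$, there is a homomorphism
$$
\Phi:CH_0(Y_K) \rightarrow \Omega^j_K
$$
which sends a closed point $y$ to $\Tr_{\kappa(y)/K}(\eta(y))$ if $y \in U_K$, and to $0$ otherwise.
\end{prop}
\begin{proof}
The formula defines $\Phi$ on $0$-cycles. Let $h:C \rightarrow Y_K$ be the normalization of an integral curve of $Y_K$, and let $f \in K(C)^\times$. We must show $\Phi(h_*\mathrm{div}(f))=0$. This is clear if $h(C)$ does not meet $U_K$. Otherwise, by (V3), the form $h^*\eta$ is regular on $C$, and its value is zero at the points mapping outside $U_K$. Therefore $\Phi(h_*z)=\Tr_{\kappa(z)/K}((h^*\eta)(z))$ for every closed point $z$ of $C$, and we conclude by \eqref{eq:reciprocity}.
\end{proof}

\subsection{Weighted configurations of vectors}

We begin with a form of semistable reduction. The argument is that of Langton \cite{Lan}.

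\begin{lm} \label{lm:langton}
Let $E$ be a discretely valued field with ring of integers $\cO$, and let $u_1,\dots,u_N \in E^c$ be in general position. Let $b' \in \ZZ^N$ satisfy $0<cb'_i \leq |b'|$ for all $i$. After applying an element of $\GL_c(E)$ and rescaling each vector, the $u_i$ lie in $\cO^c$, their reductions are nonzero, and the rank function $\rho$ of these reductions satisfies
$$
c\,b'(F) \leq |b'|\,\rho(F) \quad \text{for all } F \subset [N].
$$
\end{lm}
\begin{proof}
Consider the integer valued function on $\GL_c(E)$:
$$
\phi(g)=c\sum_i b'_i\,v(gu_i)-|b'|\,v(\det g).
$$
For any subset $B$ with $c$ elements, we have
$$
\sum_{i \in B} v(gu_i)-v(\det g) \leq v\big(\det(u_i)_{i \in B}\big)<\infty.
$$
The vector $cb'/|b'|$ lies in $[0,1]^N$ and has sum $c$, so it is a convex combination of the characteristic vectors of such subsets. Thus $\phi$ is bounded above. Changing coordinates, we can assume it is maximal at $g=1$. Rescaling the $u_i$ changes $\phi$ by a constant, so we can also assume $v(u_i)=0$ for all $i$.

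Given $F$, use $\GL_c(\cO)$ to arrange that the reductions of the $u_i$, $i \in F$, span the first $\rho(F)$ coordinate axes. Let $g$ be diagonal, with $\rho(F)$ entries equal to $1$ followed by $c-\rho(F)$ entries equal to the inverse of a uniformizer. Then $v(gu_i) \geq 0$ for $i \in F$, and $v(gu_i) \geq -1$ for all $i$. We get
$$
0=\phi(1) \geq \phi(g) \geq -c\big(|b'|-b'(F)\big)+|b'|\big(c-\rho(F)\big)=c\,b'(F)-|b'|\,\rho(F). \qedhere
$$
\end{proof}

We will need strict inequalities, and also integral weights, since they will be exponents of a monomial. To get both, we use the following result (\cite{Fuj}; see also \cite[chap.~15]{Fra}).

\begin{thm}[Fujishige] \label{thm:fujishige}
Let $f$ be an integer valued function on the subsets of $[N]$ such that $f(\emptyset)=0$ and
$$
f(F)+f(F') \geq f(F \cap F')+f(F \cup F')
$$
whenever $F \cap F' \neq \emptyset$ and $F \cup F' \neq [N]$. Assume that for any partition of $[N]$ into nonempty subsets $F_1,\dots,F_t$, $t \geq 2$,
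$$
\sum_j f(F_j) \geq f([N]), \qquad \sum_j f([N]-F_j) \geq (t-1)f([N]).
$$
Then there exists $b \in \ZZ^N$ such that $|b|=f([N])$ and $b(F) \leq f(F)$ for all $F$.
\end{thm}

\begin{df} \label{df:stable}
Let $a_1,\dots,a_N$ be nonzero vectors spanning $k^c$, and let $\tau>0$ be an integer. A \emph{stable weight of level $\tau$} is a vector $b \in \ZZ^N$ such that $|b|=c\tau$ and
$$
b(F) \leq \tau\rho(F)-1 \quad \text{for } \emptyset \neq F \subsetneq [N].
$$
\end{df}
Taking for $F$ the complement of one index, we see that $b_i \geq 1$ for all $i$.

\begin{lm} \label{lm:weights}
Let $a_1,\dots,a_N \in k^c$ be nonzero, and let $\tau \geq c+1$. Assume there exist positive integers $b'_i$ such that $|b'|=c(\tau-1)+1$ and $b'(F) \leq (\tau-1)\rho(F)$ whenever $\rho(F)<c$. Then the $a_i$ span $k^c$ and admit a stable weight of level $\tau$.
\end{lm}
\begin{proof}
The first assertion follows by taking $F=[N]$. We apply Theorem \ref{thm:fujishige} to the function given by $f(\emptyset)=0$, $f([N])=c\tau$ and $f(F)=\tau\rho(F)-1$ otherwise. The submodularity assumption follows from that of $\rho$. Consider a partition $F_1,\dots,F_t$ with $t \geq 2$.

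Each $\rho(F_j)$ is positive. If we had $\sum_j \rho(F_j) \leq c$, all these ranks would be less than $c$, and we would get $|b'| \leq c(\tau-1)$. So $\sum_j \rho(F_j) \geq c+1$, and
$$
\sum_j f(F_j) \geq (\tau-1)\sum_j \rho(F_j) \geq (\tau-1)(c+1) \geq c\tau.
$$

Next put $n_j=c-\rho([N]-F_j)$ and $n=\sum_j n_j$. We have $b'(F_j) \geq (\tau-1)n_j+1$: this is trivial if $n_j=0$, and otherwise it is the assumption for $[N]-F_j$. Summing over $j$ gives $t \leq (\tau-1)(c-n)+1$. As $t \geq 2$, we deduce $n<c$, and then $t \leq \tau(c-n)$. Therefore
$$
\sum_j f([N]-F_j)=\tau(tc-n)-t \geq (t-1)c\tau. \qedhere
$$
\end{proof}

\begin{lm} \label{lm:mumford}
Let $b$ be a stable weight of level $\tau$. Let $L/k$ be a field with a discrete valuation trivial on $k$. Then for any $\chi \in \GL_c(L)$,
$$
\sum_i b_i\,v(\chi a_i) \leq \tau\,v(\det\chi).
$$
\end{lm}
\begin{proof}
The subspaces $V_n=\{a \in k^c \mid v(\chi a) \geq n\}$ form a finite decreasing filtration of $k^c$. Let $z_1,\dots,z_c$ be a basis of $k^c$ adapted to it. The total weight of the $a_i$ lying in $V_n$ is at most $\tau\dim V_n$, with equality when $V_n$ is $0$ or $k^c$. Summing over $n$, we get
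$$
\sum_i b_i\,v(\chi a_i) \leq \tau\sum_j v(\chi z_j) \leq \tau\,v(\det\chi). \qedhere
$$
\end{proof}

\subsection{Witt vectors}

\begin{num} \label{num:witt}
We use the ring $W_{r+1}(A)$ of $p$-typical Witt vectors $(z_0,\dots,z_r)$, with Teichm\"uller lifts $[z]=(z,0,\dots,0)$ (see \cite[II, \S 6]{Ser}). The ghost components
$$
\gh_j(z_0,\dots,z_r)=\sum_{l \leq j} p^lz_l^{p^{j-l}}
$$
are ring homomorphisms. They identify $W_{r+1}(A)$ with $A^{r+1}$ if $A$ is a $\QQ$-algebra. If $pA=0$, then $p \cdot (z_0,\dots,z_r)=(0,z_0^p,\dots,z_{r-1}^p)$.

Define polynomials $S_j \in \ZZ[z_1,\dots,z_N]$, homogeneous of degree $p^j$, by $\sum_i [z_i]=(S_0,\dots,S_r)$. Applying $\gh_j$, differentiating and dividing by $p^j$, we obtain
\begin{equation} \label{eq:dwitt}
\sum_i z_i^{p^j-1}dz_i=dS_j+\sum_{l<j} S_l^{p^{j-l}-1}dS_l.
\end{equation}
\end{num}

\section{The proof} \label{sec:proof}

We keep the assumptions of Theorem \ref{thm:main} and the integers $\tau$, $\theta$ of Lemma \ref{lm:numbers}.

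\subsection{The model}

\begin{num} \label{num:normalize}
Fix a field isomorphism $\CC \simeq \overline{\QQ}_p$. Then the $u_i$ have coordinates in a finite extension $E$ of $\QQ_p$. We let $\cO$ be its ring of integers and $k$ its residue field.

By definition of $\tau$, we have $0 \leq c(\tau-1)+1-N<c$. So we can choose $b' \in \{1,2\}^N$ with $|b'|=c(\tau-1)+1$. As $\tau \geq 3$, Lemma \ref{lm:langton} applies, and we normalize the $u_i$ accordingly. The rank function of their reductions then satisfies $b'(F) \leq (\tau-1+1/c)\rho(F)$. If $\rho(F)<c$, this implies $b'(F) \leq (\tau-1)\rho(F)$, because $b'(F)$ is an integer.

Let $e$ be the torsion order of $X=X_u$. We now enlarge $E$, which does not change $\rho$, so that:
\begin{itemize}
\item there is a point $o \in X(E)$ such that $e(\delta-o)=0$ in $CH_0(X_{E(X)})$;
\item there is an element $\varpi \in \cO$ such that $\varpi^{p^r}=p$;
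\item each coordinate $u_{\alpha i}$ of $u_i$, $1 \leq \alpha \leq c$, has a $p^r$-th root $\tilde a_{\alpha i} \in \cO$.
\end{itemize}
Let $a_i \in k^c$ be the reduction of $(\tilde a_{\alpha i})_\alpha$. Since $a_i^{(r)}$ is the reduction of $u_i$, the vectors $a_i$ also have rank function $\rho$. By Lemma \ref{lm:weights}, they admit a stable weight $b$ of level $\tau$, which we fix. According to Lemma \ref{lm:numbers},
\begin{equation} \label{eq:excess}
b_i \geq 1, \qquad \sum_i (b_i-1)=c\tau-N \leq 2c-2.
\end{equation}
\end{num}

\begin{num} \label{num:model}
Give degree $1$ to the $x_i$, and introduce variables $t_{\alpha j}$ of degree $mp^{j-1}$, for $1 \leq \alpha \leq c$ and $1 \leq j \leq r$. Consider the following equations in $W_{r+1}(\cO[x,t])$:
\begin{equation} \label{eq:model}
\sum_i [\tilde a_{\alpha i}x_i^m]=\big(p-[\varpi]\big)\cdot(t_{\alpha 1},\dots,t_{\alpha r},0),
\qquad 1 \leq \alpha \leq c.
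\end{equation}
The component of index $j$ of each equation is homogeneous of degree $mp^j$. So these $c(r+1)$ components define a closed subscheme $\cY$ of $\operatorname{Proj}\cO[x,t]$. We let $Y$ be its special fiber.

Put $w_i=x_i^ma_i$, and let $W$ be the matrix with columns $w_1,\dots,w_N$ and rows $W_1,\dots,W_c$. By paragraph \ref{num:witt}, the equations of $Y$ are
\begin{equation} \label{eq:special}
S_0(W_\alpha)=0, \qquad t_{\alpha j}^p=S_j(W_\alpha) \quad (1 \leq \alpha \leq c,\ 1 \leq j \leq r).
\end{equation}
We denote by $\hat Y$ the affine scheme that they define. The map $(x,t) \mapsto (x_i^m)_i$ makes $\hat Y$ finite and flat over the linear space
$$
V=\Big\{(z_1,\dots,z_N) \ \Big|\ \sum_i z_ia_i=0\Big\},
$$
which has dimension $N-c$.
\end{num}

\begin{lm} \label{lm:model}
The scheme $\cY$ is proper and flat over $\cO$, and its generic fiber is isomorphic to $X$.
\end{lm}
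\begin{proof}
Properness is clear. Over $E$, the equations \eqref{eq:model} are equivalent to their ghost components:
$$
\sum_i (\tilde a_{\alpha i}x_i^m)^{p^j}=\big(p-\varpi^{p^j}\big)\gh_j(t_{\alpha 1},\dots,t_{\alpha r},0),
\qquad 0 \leq j \leq r.
$$
For $j<r$ the first factor on the right is nonzero, and the equations successively express the $t_{\alpha,j+1}$ as polynomials in $x$. For $j=r$ this factor is zero, and we get the equations of $X$.

The equations \eqref{eq:special} show that the $x_i$ have no common zero on $Y$, hence none on $\cY$. Thus $\cY$ is covered by the charts $x_i=1$. In each of them it is cut out by $c(r+1)$ equations in an affine space of dimension $N-1+cr$ over $\cO$. The special fiber has pure dimension $N-1-c$, the expected one, so $\cY$ is flat.
\end{proof}

\subsection{The differential form}

\begin{num}
Let $A$ be the matrix with $c(r+1)$ rows obtained by stacking $W,W^{(1)},\dots,W^{(r)}$. For $J \subset [N]$ with $c(r+1)$ elements, the corresponding maximal minor $\Delta_J$ of $A$ is a homogeneous polynomial of degree $c\sigma$ in $x$. Let $\hat U \subset \hat Y$ be the open subscheme where all the $x_i$ are invertible and $A$ has rank $c(r+1)$. Let $U=\hat U/\GG$ be its image in $Y$.
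\end{num}

\begin{lm} \label{lm:dense}
The open subscheme $\hat U$ is dense in $\hat Y$.
\end{lm}
\begin{proof}
The generic points of $\hat Y$ map to that of $V$. So we can work over the field $k(V)$, with $w_i=z_ia_i$.

The $a_i$ lying outside a given hyperplane of $k^c$ have total weight at least $\tau$. By \eqref{eq:excess} and Lemma \ref{lm:numbers}, their number is at least
\begin{equation} \label{eq:cocircuit}
\tau-(2c-2)>c(r+2).
\end{equation}
In particular, no $z_i$ vanishes identically on $V$.

Suppose the rows of $A$ are dependent, and let $j$ be minimal such that the rows of $W,\dots,W^{(j)}$ are dependent. Write
$$
\chi_0W+\chi_1W^{(1)}+\dots+\chi_jW^{(j)}=0
$$
with row vectors $\chi_l$, not all zero. The maximal minors of the stack $W^{(1)},\dots,W^{(j)}$ are the $p$-th powers of those of $W,\dots,W^{(j-1)}$, so the minimality of $j$ implies $\chi_0 \neq 0$. Differentiating the $i$-th entry of the relation, we see that $(\chi_0a_i)\,dz_i$ lies in the span $D$ of the differentials of the entries of the $\chi_l$. We have $\dim D \leq c(r+1)$. By \eqref{eq:cocircuit}, $\chi_0a_i \neq 0$ for more than $c(r+2)$ indices $i$. But the space of linear relations between the $dz_i$ has dimension $c$, so $\dim D>c(r+1)$. This is a contradiction.
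\end{proof}

\begin{num} \label{num:omega}
By \eqref{eq:dwitt}, and because $m$ is prime to $p$, the differentials of the equations \eqref{eq:special} generate on $\hat U$ the same module as the entries of the column vector $A \cdot (\dlog x_i)_i$. Therefore $\hat U$ is smooth, and so is $U$. Where $\Delta_J \neq 0$, a basis of $\Omega^1_{\hat U}$ is given by the $\dlog x_i$, $i \notin J$, together with the $dt_{\alpha j}$.

Put $q=N-c(r+1)$; note that $q \geq 2$. By Cramer's rule, there is a nowhere vanishing $q$-form $\omega$ on $\hat U$ such that, for every $J$,
\begin{equation} \label{eq:omega}
\Delta_J\,\omega=\pm\bigwedge_{i \notin J} \dlog x_i.
\end{equation}
This is the analogue, for our cover, of the line bundle of forms used in \cite{Kol}.

Choose a basis $B_0 \subset [N]$. By Lemma \ref{lm:dense}, we can also choose a maximal minor $\Delta'$ of the stack $W,W^{(1)}$ which is nonzero at the generic point of $V$. It has degree $cm(p+1)$. We define
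\begin{equation} \label{eq:s}
s=\prod_i x_i^{b_i} \cdot \Big(\prod_{i \in B_0} x_i\Big)^{\sigma-\tau-m(p+1)\theta} \cdot (\Delta')^\theta,
\qquad \hat\eta=s\,\omega.
\end{equation}
The exponents are nonnegative, and $s$ has degree $c\sigma$. So $\hat\eta$ is invariant under $\GG$. The coordinate $x_1$ identifies $\hat U$ with $\GG \times U$, and we can write uniquely
\begin{equation} \label{eq:eta}
\hat\eta=\dlog x_1 \wedge \eta+\eta'
\end{equation}
where $\eta$ and $\eta'$ are forms on $U$, of degrees $q-1 \geq 1$ and $q$.

The form $\eta$ is the contraction of $\hat\eta$ with the vector field generating the action of $\GG$. Each $\dlog x_i$ takes the value $1$ on this vector field. Thus \eqref{eq:omega} shows that $\eta$ is nonzero at every generic point of $Y$.
\end{num}

\subsection{The estimate}

\begin{prop} \label{prop:estimate}
Let $R$ be a discrete valuation ring essentially of finite type over $k$. Consider a point $(x,t) \in \hat Y(R)$ with $\min_i v(x_i)=0$, whose generic point lies in $\hat U$ and whose closed point does not. Then the pullback of $\hat\eta$ satisfies $v(\hat\eta)>0$.
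\end{prop}
\begin{proof}
Let $L$ be the fraction field of $R$ and $\pi$ a uniformizer. Choose a basis $B \subset [N]$ for which
$$
\mu=\sum_{i \in B} v(x_i)
$$
is minimal. Let $g \in \GL_c(L)$ be the matrix with columns $w_i$, $i \in B$, so that $v(\det g)=m\mu$. Put $M=g^{-1}W$. By Cramer's rule and the minimality of $\mu$, the entries of $M$ lie in $R$. We also put
$$
\Sigma=\sum_i b_i\,v(x_i)-\tau\mu.
$$

\medskip
\noindent (1) \textit{The minors.}
For $0 \leq j \leq r$, let $e_j$ be the least valuation of a maximal minor of the stack $M,M^{(1)},\dots,M^{(j)}$. It is finite because the generic point lies in $\hat U$. It is zero for $j=0$ because $M$ contains an identity matrix.

For $j \geq 1$, let $H_j \subset R^N$ be the saturation of the module generated by the rows of $M^{(1)},\dots,M^{(j)}$. Let $\lambda^{(j)}$ be the least valuation of a maximal minor of the rows of $M$, viewed in the free module $R^N/H_j$. The least valuation of a maximal minor of the stack $M^{(1)},\dots,M^{(j)}$ is $pe_{j-1}$, so that
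$$
e_j=\lambda^{(j)}+pe_{j-1}.
$$
As $H_j \subset H_{j+1}$, we have $\lambda^{(j)} \leq \lambda^{(j+1)}$. Put $\lambda=\lambda^{(r)}$. Using $e_1=\lambda^{(1)}$ and $\theta \leq p^{r-1}$, we get
$$
e_r-\theta e_1=(p^{r-1}-\theta)\lambda^{(1)}+\sum_{j=2}^r p^{r-j}\lambda^{(j)} \leq (P-\theta)\lambda.
$$

Since $W^{(j)}=g^{(j)}M^{(j)}$, we can fix a subset $J$ such that $v(\Delta_J)=\sigma\mu+e_r$. For the same reason, $v(\Delta') \geq m(p+1)\mu+e_1$. Moreover $\sum_{i \in B_0} v(x_i) \geq \mu$. Put
$$
\nu=v\Big(\bigwedge_{i \notin J} \dlog x_i\Big) \geq 0.
$$
Then \eqref{eq:omega} and \eqref{eq:s} give
\begin{equation} \label{eq:step1}
v(\hat\eta) \geq \Sigma+\nu-(P-\theta)\lambda.
\end{equation}

\medskip
\noindent (2) \textit{The case $\lambda=0$.}
For $n \geq 1$, the set $T_n=\{i \mid v(x_i)<n\}$ is not empty. It contains exactly $\rho(T_n)$ elements of $B$: otherwise an element of $B-T_n$ could be exchanged for an element of $T_n$, lowering $\mu$. Therefore
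$$
\Sigma=\sum_{n \geq 1} \big(\tau\rho(T_n)-b(T_n)\big).
$$
As $b$ is stable, $\Sigma>0$ unless all the $x_i$ are units. Assume $\lambda=0$, so that $e_r=0$. If all the $x_i$ were units, $\Delta_J$ would be a unit and the closed point would lie in $\hat U$. Thus $\Sigma>0$, and \eqref{eq:step1} concludes in this case.

\medskip
\noindent (3) \textit{A lower bound for $\nu$.}
We apply the theory of elementary divisors to the rows of $M$ in $R^N/H_r$. There exist $\varphi \in \GL_c(R)$ and integers $\lambda_1,\dots,\lambda_c \geq 0$ with sum $\lambda$ such that the $\alpha$-th row of $\varphi M$ lies in $H_r+\pi^{\lambda_\alpha}R^N$. Denote by $y_{\alpha i} \in R$ the entries of $\varphi M$, by $M_i$ the columns of $M$, and by $\chi_\alpha$ the rows of $\varphi g^{-1}$. We get two expressions:
$$
y_{\alpha i}=(\chi_\alpha a_i)\,x_i^m=\sum_{j=1}^r \psi_{\alpha j}M_i^{(j)}+\epsilon_{\alpha i},
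\qquad v(\epsilon_{\alpha i}) \geq \lambda_\alpha,
$$
where the $\psi_{\alpha j}$ are row vectors with entries in $L$, independent of $i$.

Let $D_\alpha \subset \Omega^1_L$ be spanned by the differentials of the entries of $\chi_\alpha,\psi_{\alpha 1},\dots,\psi_{\alpha r}$. Its dimension is at most $c(r+1)$. The entries of $a_i$ and $M_i^{(j)}$, $j \geq 1$, have differential zero, so differentiation gives
\begin{equation} \label{eq:diff}
m\,y_{\alpha i}\dlog x_i-d\epsilon_{\alpha i} \in D_\alpha.
\end{equation}
Put
$$
\gamma_i=\max\Big(0,\ \max_\alpha\big(\lambda_\alpha-v(y_{\alpha i})\big)\Big) \leq \lambda,
\qquad \Gamma=\sum_i \gamma_i.
$$
If $\gamma_i>0$, choose an index $\alpha(i)$ where the maximum is reached; then $\gamma_i \leq \lambda_{\alpha(i)}$. By \eqref{eq:diff} and (V1), we can write
$$
\dlog x_i=\xi_i+\zeta_i, \qquad v(\xi_i) \geq \gamma_i, \quad \zeta_i \in D_{\alpha(i)}.
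$$
Necessarily $v(\zeta_i) \geq 0$. If $\gamma_i=0$, we take $\xi_i=\dlog x_i$ and $\zeta_i=0$.

Expand the product of the $\xi_i+\zeta_i$, $i \notin J$. For each $\alpha$, a nonzero term contains at most $c(r+1)$ factors $\zeta_i$ with $\alpha(i)=\alpha$. By (V2), its valuation is at least
$$
\sum_{i \notin J} \gamma_i-c(r+1)\sum_\alpha \lambda_\alpha.
$$
As $J$ has $c(r+1)$ elements, we obtain
\begin{equation} \label{eq:step3}
\nu \geq \Gamma-2c(r+1)\lambda.
\end{equation}

\medskip
\noindent (4) \textit{A lower bound for $\Sigma$.}
Consider the matrix $\chi=\diag(\pi^{-\lambda_\alpha})\,\varphi g^{-1}$. We have $v(\det\chi)=-\lambda-m\mu$ and
$$
v(\chi a_i)=\min_\alpha\big(v(y_{\alpha i})-\lambda_\alpha\big)-m\,v(x_i) \geq -\gamma_i-m\,v(x_i).
$$
Lemma \ref{lm:mumford} therefore gives $m\Sigma \geq \tau\lambda-\sum_i b_i\gamma_i$. Using \eqref{eq:excess} and $\gamma_i \leq \lambda$, we deduce
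\begin{equation} \label{eq:step4}
m\Sigma \geq (\tau-2c+2)\lambda-\Gamma.
\end{equation}

\medskip
\noindent (5) \textit{The case $\lambda>0$.}
As $\nu \geq 0$, we have $m\nu \geq \nu$. Multiply \eqref{eq:step1} by $m$ and insert \eqref{eq:step3} and \eqref{eq:step4}. The terms $\Gamma$ cancel, and there remains
$$
m\,v(\hat\eta) \geq \big(\tau-mP+m\theta-2c(r+2)+2\big)\lambda.
$$
This is positive by point (3) of Lemma \ref{lm:numbers}.
\end{proof}

\begin{cor} \label{cor:boundary}
The form $\eta \in H^0(U,\Omega^{q-1})$ vanishes at the boundary.
\end{cor}
\begin{proof}
Consider $h:\Spec R \rightarrow Y$ as in Definition \ref{df:boundary}. As the $x_i$ have no common zero on $Y$, it lifts to a point $(x,t) \in \hat Y(R)$ with $\min_i v(x_i)=0$. Let $z$ be a new variable and $R'=R[z]_{(\pi)}$. Apply Proposition \ref{prop:estimate} to the translate of $(x,t)$ by $z \in \GG(R')$. We have
$$
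\Omega^1_{R'}(\log)=\big(R' \otimes_R \Omega^1_R(\log)\big) \oplus R'\dlog z.
$$
By \eqref{eq:eta}, the coefficient of $\dlog z$ in the pullback of $\hat\eta$ is $h^*\eta$. Hence $v(h^*\eta)>0$.
\end{proof}

\subsection{The specialization}

We can now finish the proof of Theorem \ref{thm:main}. Let $y$ be a generic point of $Y$ and $K$ its residue field. By Lemma \ref{lm:dense} and paragraph \ref{num:omega}, $Y$ is smooth at $y$. Since $\cY$ is flat over $\cO$, the local ring $\cO_{\cY,y}$ is a discrete valuation ring. Its fraction field is $E(X)$ and its residue field is $K$.

The base change of $\cY$ to this ring gives a specialization homomorphism \cite[\S 20.3]{Ful}
$$
CH_0(X_{E(X)}) \rightarrow CH_0(Y_K),
$$
which sends a rational point to its reduction. The reduction of $\delta$ is the tautological point $y \in Y(K)$, and that of $o$ is a point $\bar o \in Y(k)$. Thus $e(y-\bar o)=0$ in $CH_0(Y_K)$.

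By Corollary \ref{cor:boundary} and Proposition \ref{prop:obstruction}, the form $\eta$ defines a homomorphism $\Phi:CH_0(Y_K) \rightarrow \Omega^{q-1}_K$. We have $\Phi(y)=\eta(y) \neq 0$. On the other hand $\Phi(\bar o)=0$, because $\bar o$ is defined over $k$ and $\Omega^{q-1}_k=0$. Hence $e \cdot \eta(y)=0$ in a vector space of characteristic $p$, and $p$ divides $e$. \qed

\section{Some further comments}

\subsection{Index one}

For any prime factor $p$ of $d$, we have $\sigma \geq d+1$ and $r \leq \log_2 d$. Thus Theorem \ref{thm:main} and paragraph \ref{num:torsion} give:

\begin{cor} \label{cor:index_one}
Assume $d \geq 8c(2+\log_2 d)$. Let $X \subset \PP^{cd}_\CC$ be any smooth complete intersection of $c$ diagonal hypersurfaces of degree $d$. Then every prime factor of $d$ divides the torsion order of $X$. In particular, $X$ is not retract rational.
\end{cor}

\begin{ex}
For $d=p$ prime, condition (a) of Theorem \ref{thm:main} reads $p \geq 6c-1$. For instance, whenever $z_1,\dots,z_{23} \in \CC$ are pairwise distinct, the Fano variety
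$$
\sum_{i=1}^{23} x_i^{11}=\sum_{i=1}^{23} z_ix_i^{11}=0
$$
in $\PP^{22}$ is not stably rational.
\end{ex}

\begin{rem}
Some lower bound on $d$ is needed. The Fermat cubic surface and the diagonal intersections of two quadrics in $\PP^4$ have index one and are rational.
\end{rem}

\subsection{Higher index}

\begin{num}
The range of the theorem is largest when $p=2$. If $d=2m$ with $m$ odd and $m \geq 6c-2$, condition (a) holds, and all indices up to $c(m-1)+1$ are covered.

If $d=2^r \geq 8c(r+2)$, then $\sigma=2d-1$, and all indices up to $c(d-2)+1$ are covered. The extreme case consists of Fano varieties of dimension $c(2d-3)$ and index $c(d-2)+1$.
\end{num}

\subsection{Nearby complete intersections}

The proof uses the equations only through the special fiber $Y$, so it also applies to a $p$-adic neighborhood of each diagonal complete intersection.

\begin{prop}
Keep the assumptions of Theorem \ref{thm:main}, and normalize the $u_i$ as in paragraph \ref{num:normalize}. Let $G_1,\dots,G_c \in \cO[x]$ be forms of degree $d$ such that the equations
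$$
\sum_i u_{\alpha i}x_i^d+p^{r+1}G_\alpha(x)=0, \qquad 1 \leq \alpha \leq c,
$$
define a smooth complete intersection. Then its torsion order is divisible by $p$.
\end{prop}
\begin{proof}
Add the Witt vector $(0,\dots,0,pG_\alpha)$ to the left hand side of \eqref{eq:model}. This changes neither the special fiber nor the ghost components of index less than $r$, and it adds $p^{r+1}G_\alpha$ to the last ghost component. The rest of the proof is unchanged.
\end{proof}

\end{document}
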